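\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddc}{dd^c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{leftmargin=*,label=\textnormal{(\roman*)}}
\numberwithin{equation}{section}

\begin{document}
\title{K\"ahler--Ricci Flow from Arbitrary Isolated Conical Singularities}
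\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(Y,g_0)$ be a compact K\"ahler space with finitely many singular points, at each of which the metric and the complex structure converge to those of a K\"ahler cone. We assume no holomorphic identification with the cone, no local potential, no rate of convergence, and nothing about the cone. We show that $Y$ is the initial condition of a canonical K\"ahler--Ricci flow, whose tangent flow at each singular point is an expanding soliton determined by the cone. A smooth flow with a $C/t$ curvature bound exists if and only if the cones have smooth canonical models. This extends a theorem of Chen, Hallgren and Lavoyer to all isolated conical singularities.
\end{abstract}
\maketitle

\section{Introduction}

A Ricci flow coming out of an isolated conical singularity is expected to resemble, at small scales, an expanding soliton asymptotic to the cone. Gianniotis and Schulze \cite{GS} constructed such flows for positively curved cones. Their notion of conical singularity is purely Riemannian: in some smooth chart, the rescaled metrics converge to the cone.

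In the K\"ahler setting, weak flows from singular data exist in great generality \cite{ST,BG,GZ,DL}, but these constructions say little about the geometry near a singular point. Chen, Hallgren and Lavoyer \cite[Theorem A]{CHL} obtained a $C/t$ curvature bound and expanding tangent flows, with no sign condition on the curvature, under three assumptions:
\begin{enumerate}[label=(\alph*)]
\item each singular germ is biholomorphic to its cone;
\item in this holomorphic chart, the metric differs from the cone metric by $\sqrt{-1}\partial\db$ of a function which is $o(r^2)$, with derivatives;
\item each cone has a smooth canonical model.
\end{enumerate}
In \cite{CHL2} they verify (a) and (b) at finite-time singularities which are approximated holomorphically by an asymptotically conical shrinker, and they also treat certain cone metrics on $\C^n/\mathbb Z_k$.

These assumptions exclude very simple examples. For the Fubini--Study metric on a projective hypersurface, (c) fails at a node and (a) fails at a general ordinary point of multiplicity at least four. In this paper we remove all three, and work with the direct K\"ahler analogue of the definition in \cite{GS}.

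\begin{definition}\label{def:space}
Let $(X,J,g_0)$ be a connected K\"ahler manifold of dimension $n\ge2$ whose metric completion $Y=X\cup\{y_1,\dots,y_Q\}$ is compact. We say that $(Y,g_0)$ has \emph{isolated conical singularities} modeled on the K\"ahler cones $\cC_i$, with smooth compact connected links, if there are diffeomorphisms $\phi_i$ from $\{0<r<r_0\}\subset\cC_i$ onto punctured neighborhoods of $y_i$ such that, for all $j\ge0$,
\[
r^j|\nabla^j(\phi_i^*g_0-g_{\cC_i})|+r^j|\nabla^j(\phi_i^*J-J_{\cC_i})|\longrightarrow0\qquad\text{as }r\to0 .
\]
\end{definition}

We will see that $Y$ is then a normal complex space. It therefore has a canonical model $\pi:M\to Y$, which may be singular. Let $\Omega$ be the volume form on $X$ defined by a smooth Hermitian metric on $K_M$. We call a smooth K\"ahler--Ricci flow $\omega(t)$ on $X\times[0,T]$ with $\omega(0)=\omega_0$ \emph{canonical} if
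\begin{equation}\label{eq:w}
w(t):=\int_0^t\log\frac{\omega(s)^n}{\Omega}\,ds\quad\text{is bounded on }X\times[0,T].
\end{equation}
This is the bounded potential condition of Song and Tian \cite{ST}. We write $E_i\to\cC_i$ for the canonical models of the cones and $\delta_\rho$ for dilation by $\rho$.

\begin{mtheorem}\label{main}
Let $(Y,g_0)$ be as in Definition \ref{def:space}. Then $Y$ is a normal complex space, and for some $T>0$ there is a unique canonical K\"ahler--Ricci flow $(g(t))_{t\in[0,T]}$ starting from $g_0$. It has the following properties.
\begin{enumerate}
\item\label{A1} The metric completions of $(X,g(t))$ converge to $Y$ in the Gromov--Hausdorff topology as $t\to0^+$.
\item\label{A2} As $\rho\to0^+$, the flows $\rho^{-2}(\phi_i\circ\delta_\rho)^*g(\rho^2t)$ converge locally smoothly on $(\cC_i\setminus\{o\})\times[0,\infty)$ to the self-similar flow $g_{E_i}(t)$ of a gradient K\"ahler--Ricci expander. This expander depends only on $\cC_i$, and it extends to $E_i$ as a positive current with locally bounded potentials.
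\item\label{A3} Suppose that all $E_i$ are smooth. Then $M$ is smooth, $g(t)$ extends to a K\"ahler metric on $M$ for $t>0$, and
\[
\max_M|\Rm(g(t))|\le C/t .
\]
Moreover $g_{E_i}$ is the complete asymptotically conical expander of \cite{CD,CDS}, and there are smooth embeddings $\Psi_\rho$ of an exhaustion of $E_i$ onto neighborhoods of $\pi^{-1}(y_i)$ such that $\rho^{-2}\Psi_\rho^*g(\rho^2t)\to g_{E_i}(t)$ and $\Psi_\rho^*J\to J_{E_i}$ locally smoothly on $E_i\times(0,\infty)$.
\item\label{A4} Let $M'\to Y$ be a resolution which is an isomorphism over $X$, and let $(g'(t))_{t\in(0,T']}$ be a K\"ahler--Ricci flow on $M'$ converging locally smoothly to $g_0$ on $X$. Then $M'\cong M$ over $Y$, and $g'(t)=g(t)$ whenever both are defined.
\item\label{A5} If a flow as in \ref{A4} satisfies $|\Rm|\le C/t$, then all $E_i$ are smooth.
\end{enumerate}
\end{mtheorem}

\begin{remark}
Parts \ref{A1}, \ref{A3} and \ref{A4} give the conclusions of \cite[Theorem A]{CHL} without (a) and (b), and without the scalar curvature and cohomology assumptions in the uniqueness statement there. The one difference concerns base points: for $p\in\pi^{-1}(y_i)$ the points $\Psi_\rho^{-1}(p)$ stay in a compact set, and we claim their convergence only along subsequences. By \ref{A5}, assumption (c) is exactly what is needed for a smooth flow with a $C/t$ bound.
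\end{remark}

\begin{remark}
When $E_i$ is singular, we prove no curvature bound near the exceptional set, and the convergence in \ref{A2} is asserted only away from it. We also leave open whether smoothness of $M$ alone forces the $E_i$ to be smooth.
\end{remark}

An ordinary point of a hypersurface is one whose projectivized tangent cone is smooth.

\begin{mcor}\label{cor}
Let $Y\subset\mathbb P^{n+1}$ be a hypersurface whose singularities are ordinary points of multiplicities $d_i\ge2$, with the restricted Fubini--Study metric. Then Theorem \ref{main} applies. A smooth K\"ahler--Ricci flow as in \ref{A4} exists if and only if all $d_i\ge n+1$. In that case it lives on the blow-up of the singular points and satisfies \ref{A3}.
\end{mcor}

\noindent\textbf{Overview.} The main difficulty is that the expander cannot be glued into $Y$ holomorphically, since $M$ and $E_i$ are in general different complex spaces near their exceptional sets. Section \ref{sec:prelim} fixes notation, and Section \ref{sec:complex} compares the two spaces. We solve $\db$ in scale-invariant weighted spaces, where a Hardy inequality makes up for the lack of a Ricci bound and of a rate. A three-annulus argument, in the spirit of Donaldson and Sun \cite{DS}, then embeds the rescalings of $Y$ close to the cone at all smaller scales simultaneously. This allows us to move holomorphic polydiscs from the cone to $Y$. Pluricanonical forms are moved by adapting P\u aun's version \cite{Pa} of Siu's extension argument \cite{Siu,Ka}.

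Section \ref{sec:est} contains scale-invariant estimates for the flow. Apart from Lemma \ref{lem:schwarz}, they rest on the comparison principle and on local regularity, so the singularities of $M$ do not affect them. In Section \ref{sec:proof} we construct the flow and identify its blow-up limits through their growth at the vertex. We then prove the remaining statements.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notation}
We write $\ddc=\sqrt{-1}\partial\db$ and $\Delta=\tr_\omega\ddc$, and the flow is $\partial_t\omega=-\Ric(\omega)$. We abbreviate plurisubharmonic to psh. All constructions near the singular points are local, so we assume that there is only one, $y$, with cone $\cC$, vertex $o$ and $\omega_\cC=\frac12\ddc r^2$. We regard $r$ as a function on $Y$, equal to $r_0$ outside the chart, and we decrease $r_0$ when needed. In particular
\begin{equation}\label{eq:r2}
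\omega_0\le\ddc r^2\quad\text{on }\{0<r<r_0\}.
\end{equation}

Let $Y_\rho$ denote $Y$ with the metric $\omega_\rho=\rho^{-2}\omega_0$ and the chart $\phi\circ\delta_\rho$. On $Y_\rho$ the letter $r$ denotes the rescaled radius, and $U_\rho(R)=\{0<r<R\}\subset Y_\rho$. For fixed $R$, the metric and complex structure of $U_\rho(R)$ converge to those of $\cC$ in the scale-invariant $C^j$ norms, uniformly down to the vertex. The symbol $o(1)$ refers to $\rho\to0$, and $\rho$ is always taken small. Constants $c,C>0$ do not depend on $\rho$.

\subsection{K\"ahler cones and canonical models}
The cone $\cC$ is a normal affine variety, on which the torus $\mathbb T$ generated by the Reeb field $\xi=J(r\partial_r)$ acts algebraically \cite[Theorem 3.1]{vC}. Let $V$ be the tangent bundle of $\cC\setminus\{o\}$ or a power $K^m$, $m\ge0$, of its canonical bundle. A holomorphic section $s$ of $V$ is \emph{homogeneous of degree $d$} if it is a $\mathbb T$-eigenvector and $|s|\circ\delta_\rho=\rho^d|s|$. Such sections span a finitely generated module over the coordinate ring, and they generate $V$. Their degrees form a discrete set which is bounded below, and each has finite multiplicity. A real number outside this set is called \emph{noncritical}. By Fourier expansion over $\mathbb T$, a holomorphic section on an annulus is a sum of homogeneous ones, and different degrees are orthogonal on each level set of $r$.

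\emph{Approximants} of $s$ are holomorphic sections $s_\rho$ of the corresponding bundle on $U_\rho(R_\rho)$, with $R_\rho\to\infty$, which converge to $s$ locally uniformly as tensors. By a diagonal argument it is enough to construct them on $U_\rho(R)$ for each fixed $R$.

A pluricanonical form on a punctured neighborhood of a normal isolated singularity is \emph{regular} if it extends holomorphically to one, hence any, resolution. Its pullback by a holomorphic map from a polydisc is holomorphic, because the map lifts to the resolution outside codimension two. The \emph{canonical model} is the unique modification with canonical singularities and relatively ample canonical divisor. It is the relative Proj of the ring of regular forms, and it exists by Artin's algebraization theorem and \cite{BCHM}. Automorphisms of the germ lift to it.

Locally on $M$ we have $\Omega=e^\psi|\sigma|^{2/m}$, with $\psi$ smooth and $\sigma$ a generator of $mK_M$. Since the singularities are canonical, $\Omega$ has bounded density on a resolution, and $\theta^n\le C\Omega$ for every smooth $(1,1)$-form $\theta$ on $M$. We choose $\Omega$ so that $\eta:=\ddc\log\Omega$ is a K\"ahler form near $\pi^{-1}(y)$.

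\subsection{Results from the literature}

\begin{theorem}[{\cite{CD}, \cite[Corollary B]{CDS}}]\label{thm:CDS}
If the canonical model $E$ of $\cC$ is smooth, it carries a complete gradient K\"ahler--Ricci expander with vector field $r\partial_r$, whose self-similar flow differs from $g_\cC$ by $O(tr^{-2})$, with derivatives.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Wa}, after \cite{Sa}}]\label{thm:savin}
For every $\eps>0$ there is $\eps'>0$ with the following property. If $\varphi$ is a smooth psh solution of $\dot\varphi=\log\det\varphi_{i\bar j}$ on $B_1\times(-1,0]$ with $|\varphi-|z|^2|\le\eps'$, then $|D^2(\varphi-|z|^2)|(0,0)\le\eps$.
\end{theorem}

\begin{theorem}\label{thm:BG}
Let $M$ be a compact K\"ahler space with canonical singularities, and let $\Omega$ be the volume form of a smooth metric on $K_M$.
\begin{enumerate}
\item \textnormal{\cite[Theorem 4.3.3]{BG}} Let $\theta_t$, $0\le t\le T$, be an affine path of K\"ahler forms and $\varphi_0$ a continuous $\theta_0$-psh function. Then $\dot\varphi=\log((\theta_t+\ddc\varphi)^n/\Omega)$ has a bounded continuous solution on $M_{\rm reg}\times[0,T)$, smooth for $t>0$, with $\varphi(0)=\varphi_0$.
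\item \textnormal{\cite{EGZ,Pa2}} Every K\"ahler class contains a positive current $\hat\omega$ with bounded potentials, smooth on $M_{\rm reg}$, such that $\hat\omega^n=c\,\Omega$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{NV}, after \cite{GPSS}}]\label{thm:NV}
On a fixed compact K\"ahler manifold, consider closed positive currents $\omega$ with bounded potentials which are K\"ahler metrics on a Zariski open set. Suppose that their classes are big and lie in a bounded set, and that the measures $\omega^n/\int\omega^n$ have densities bounded in $L^p$ for some $p>1$. Then there are uniform $c,q>0$ such that, in the metric completions, every ball of radius $a\le\operatorname{diam}$ has volume at least $c\,a^q\int\omega^n$.
\end{theorem}

We also use that a K\"ahler--Ricci flow which is uniformly equivalent to a fixed metric on a parabolic cylinder satisfies interior estimates of all orders \cite{SW}.

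\section{The complex structure at small scales}\label{sec:complex}

\subsection{Holomorphic functions and vector fields}

\begin{lemma}\label{lem:dbar}
There is $\lambda_0\ge2$ with the following property. Let $s$ be a homogeneous function or vector field of degree $d>\lambda_0$, and let $\lambda<d$. Then $s$ has approximants satisfying $r^j|\nabla^j(s_\rho-s)|\le o(1)\,r^\lambda$ on $U_\rho(R)$, for each $j$ and $R$.
\end{lemma}

\begin{proof}
Let $V$ be the bundle in question. We may increase $\lambda$, so we assume that $\lambda>\lambda_0$ and that $\lambda$ avoids a countable set specified below. Let $\|\cdot\|$ be the $L^2$ norm on $U=U_\rho(2R)$ with weight $r^{-2\lambda-2n}e^{-r^2}$. Let $\alpha$ be a $V$-valued $(0,1)$-form which is smooth up to $\{r=2R\}$ and vanishes near $y$.

\emph{Step 1: a Hardy inequality.} Suppose first that $\alpha$ is compactly supported and that the structure is exactly conical. Put $\tau=\log r$ and $\alpha=r^{\lambda+1}a$, and trivialize by radial parallel transport. The connection is then pulled back from the link $L$. Let $\nabla_b^{0,1}$ be the part of $\nabla^{0,1}$ orthogonal to $r\partial_r$ and $\xi$, and let $A=\lambda+1+\sqrt{-1}\nabla_\xi$. Since $A$ is symmetric on $L$ and independent of $\tau$, the quantity $\|\nabla^{0,1}\alpha\|^2$ is comparable to
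\[
\int_{\mathbb R\times L}|\partial_\tau a+Aa|^2+|\nabla_b^{0,1}a|^2=\int_{\mathbb R\times L}|\partial_\tau a|^2+|Aa|^2+|\nabla_b^{0,1}a|^2 .
\]
The operator $(A,\nabla^{0,1}_b)$ on $L$ has injective symbol. It is injective for all but countably many $\lambda$, since a symmetric operator on a separable space has countably many eigenvalues. For such $\lambda$ it controls the $H^1(L)$ norm, and so $\|\nabla\alpha\|+\|\alpha/r\|\le C\|\nabla^{0,1}\alpha\|$. This inequality persists on $Y_\rho$, where $\nabla^{0,1}\alpha$ changes by $o(1)(|\nabla\alpha|+|\alpha|/r)$. Cutting off a general $\alpha$ near $r=2R$ gives
\begin{equation}\label{eq:hardy}
\|\alpha/r\|^2\le C(\|\nabla^{0,1}\alpha\|^2+\|\alpha\|^2).
\end{equation}

\emph{Step 2: the Bochner formula.} On the cone, the curvature tensor is $O(r^{-2})$ and vanishes when one argument is $r\partial_r$ or $\xi$. The form $\ddc\log r$ is nonnegative, and comparable to $r^{-2}\omega_\cC$ orthogonally to these two vectors. Also $\db\log r\wedge\alpha$ involves only the orthogonal part of $\alpha$. The boundary of $U$ is pseudoconvex. Hence, if $\lambda_0$ is large and $\alpha$ is in the domain of the weighted adjoint $\db^*$, the Bochner--Kodaira--Morrey formula gives
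\[
\|\db\alpha\|^2+\|\db^*\alpha\|^2\ge\|\nabla^{0,1}\alpha\|^2+\|\alpha\|^2+8\|\db\log r\wedge\alpha\|^2-o(1)\|\alpha/r\|^2 .
\]
We absorb the last term by \eqref{eq:hardy}. Since $r^2\db(r^{-2}\alpha)=\db\alpha-2\db\log r\wedge\alpha$, we obtain
\begin{equation}\label{eq:basic}
\|\alpha/r\|^2\le C\bigl(\|\db^*\alpha\|^2+\|r^2\db(r^{-2}\alpha)\|^2\bigr).
\end{equation}

\emph{Step 3: solving $\db$.} Let $H_q$ be the space of $V$-valued $(0,q)$-forms $\beta$ with $\|r^q\beta\|<\infty$, and write $\db_q:H_q\to H_{q+1}$. For $\beta=r^{-2}\alpha$, inequality \eqref{eq:basic} reads $\|\beta\|_{H_1}^2\le C(\|\db_0^*\beta\|^2_{H_0}+\|\db_1\beta\|^2_{H_2})$. Such forms are dense in the graph norm, by cutoffs with gradient $O(1/r)$ at $y$ and the usual approximation at the boundary. So every $\db$-closed $\beta\in H_1$ equals $\db v$ with $\|v\|\le C\|r\beta\|$.

Let $\tilde s$ be the projection of $s$ to the bundle $V$ of $Y_\rho$. Then $|\db\tilde s|\le o(1)r^{d-1}$, with derivatives, so $\|r\db\tilde s\|=o(1)$. Solve $\db v=\db\tilde s$ and put $s_\rho=\tilde s-v$. Elliptic estimates on dyadic annuli give the pointwise bounds.
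\end{proof}

\subsection{Growth of holomorphic sections}
Fix $m\ge0$ and a noncritical $\lambda$. For a holomorphic section $s$ of $K^m$ on $U_\rho(1)$, put
\[
I_j(s)=4^{j\lambda}\int_{2^{-j-1}<r<2^{-j}}|s|^2r^{-2n}\omega_\rho^n,\qquad j\ge0 .
\]

\begin{lemma}\label{lem:three}
For small $\rho$, the sequence $I_j(s)$ is convex. Consequently, if $s=O(r^\lambda)$, then $I_j(s)$ is nonincreasing and $|s|\le CI_0(s)^{1/2}r^\lambda$ on $U_\rho(1/2)$.
\end{lemma}

\begin{proof}
On the cone, $I_j=\sum_dc_d4^{j(\lambda-d)}$ with $c_d\ge0$. Hence $I_{j-1}+I_{j+1}\ge(2+c)I_j$ there. If convexity failed along a sequence $\rho\to0$, we could rescale to $j=1$ and normalize so that $I_1=1$ and $I_0+I_2<2$. A subsequence would converge on $\{1/8<r<1\}$ to a section on the cone with $I_1=1$ and $I_0+I_2\le2$, which is impossible. The second statement follows because a bounded convex sequence is nonincreasing.
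\end{proof}

\begin{definition}\label{def:deg}
Let $\cS$ be a vector space of germs at $y$ of holomorphic sections of $K^m$ on $X$. Let $S$ be a space spanned by homogeneous sections on the cone. We say that $\cS$ \emph{degenerates to} $S$ if:
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} all elements of $\cS$ are $O(r^{-\mu})$, for some fixed $\mu$;
\item\label{D2} whenever $\rho_i\to0$ and $s_i\in\cS$ are defined on $U_{\rho_i}(1)$ and converge locally uniformly, the homogeneous components of the limit lie in $S$;
\item\label{D3} every homogeneous element of $S$ has approximants in $\cS$.
\end{enumerate}
\end{definition}

By Lemmas \ref{lem:dbar} and \ref{lem:three}, for noncritical $\lambda\ge\lambda_0$ the space $\mathcal O_\lambda$ of holomorphic functions which are $O(r^\lambda)$ degenerates to the span of the functions of degree greater than $\lambda$.

\begin{lemma}\label{lem:filt}
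Suppose that $\cS$ degenerates to $S$ and that $\lambda$ is noncritical. Let $s_1,\dots,s_k$ be a homogeneous basis of the part $S^{<\lambda}$ of degree less than $\lambda$, with any approximants $s_{l,\rho}\in\cS$.
\begin{enumerate}
\item\label{F1} If the $s_l$ have no common zero on $\cC\setminus\{o\}$, then $\sum_l|s_{l,\rho}|\ge cr^\lambda$ on $U_\rho(1)$.
\item\label{F2} If $\tau_\rho\in\cS$ are approximants of $0$, then there are constants $c_{l,\rho}\to0$ such that $|\tau_\rho-\sum_lc_{l,\rho}s_{l,\rho}|\le o(1)r^\lambda$ on $U_\rho(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a compactness statement. Let $V_i\subset\cS$ be spaces of a fixed finite dimension, defined on $U_{\rho_i}(1)$, such that $I_j(v)$ is nondecreasing in $j$ for all $v\in V_i$. Let $j_i\to\infty$. Rescale the $j_i$-th annulus to unit size and choose a basis of $V_i$ which is orthonormal on it. These sections are uniformly $O(r^\lambda)$ for $r\ge1$, by monotonicity. They are locally uniformly bounded for $r\le1$, by \ref{D1} and Lemma \ref{lem:three}. By \ref{D2}, they subconverge on $\cC\setminus\{o\}$ to an orthonormal family in $S^{<\lambda}$.

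Let $V_\rho$ be the span of the $s_{l,\rho}$. By convergence to the cone,
\begin{equation}\label{eq:incr}
I_1(v)\ge(1+c)I_0(v)\qquad\text{for }v\in V_\rho .
\end{equation}
By convexity, $I_j(v)$ increases to infinity for each nonzero $v\in V_\rho$.

Suppose that \ref{F1} fails at points $p_i\in U_{\rho_i}(1)$, with $\rho_i\to0$. Then $p_i$ lies in the closure of the $j_i$-th annulus, where $j_i\to\infty$. Apply the compactness statement to $V_{\rho_i}$. The limit is a basis of $S^{<\lambda}$, so it has no common zero. Hence there are $v_i\in V_{\rho_i}$ with $I_{j_i}(v_i)=1$ and $|v_i(p_i)|\ge c\,r(p_i)^\lambda$. Since $I_0(v_i)\le1$, the coefficients of $v_i$ in the basis $s_{l,\rho_i}$ are bounded. This is a contradiction.

For \ref{F2}, let $\cS_\lambda\subset\cS$ consist of the germs which are $O(r^\lambda)$. Let $V\subset\cS$ be finite dimensional with $V\cap\cS_\lambda=0$. Each nonzero $v\in V$ has $I_{j+1}(v)>I_j(v)$ from some index on. The index can be chosen uniformly, by compactness of the unit sphere of $V$. The compactness statement then gives $\dim V\le k$. It follows that $\cS=V_\rho\oplus\cS_\lambda$. Write $\tau_\rho=v+e$ accordingly. Since $I_1(e)\le I_0(e)$,
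\[
I_1(v)^{1/2}\le I_0(v)^{1/2}+I_0(\tau_\rho)^{1/2}+I_1(\tau_\rho)^{1/2}.
\]
With \eqref{eq:incr} this gives $I_0(v)\to0$. Thus $I_0(e)\to0$, and Lemma \ref{lem:three} applies to $e$.
\end{proof}

\subsection{Degeneration to the cone}
Take $\lambda_0$ noncritical. The constants and the functions of degree greater than $\lambda_0$ form a finitely generated ring. Choose a noncritical $\Lambda_0$ such that a homogeneous basis $x_1,\dots,x_N$ of the functions with degrees in $(\lambda_0,\Lambda_0)$ generates this ring. Then $x:\cC\to\C^N$ is the normalization of its image $\cC'$, and is an embedding away from $o$. Let $P_b$ be weighted homogeneous generators of the ideal of $\cC'$, of degrees $e_b$. Choose $\lambda_b\in[\lambda_0,e_b)$ with no degree in $[\lambda_b,e_b)$.

Let $x_\rho$ be the approximants of $x$ from Lemma \ref{lem:dbar}. We take the exponents there so close to the degrees that every monomial of degree at least $e_b$, evaluated at $x_\rho$, lies in $\mathcal O_{\lambda_b}$. By Lemma \ref{lem:filt}\ref{F1},
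\begin{equation}\label{eq:x}
cr^{\Lambda_0}\le|x_\rho|\le Cr^2\qquad\text{on }U_\rho(1).
\end{equation}

A rational vector close to $\xi$ in the Lie algebra of $\mathbb T$ gives an action $\zeta\cdot x=(\zeta^{k_a}x_a)$ of $\C^*$ which preserves $\cC'$, with positive integers $k_a$. Let $e_b'$ be the weight of $P_b$ for this action. Monomials of equal degree have the same $\mathbb T$-character. So, if the vector is close enough to $\xi$, every monomial of degree at least $e_b$ has weight at least $e'_b$.

Define $\varrho$ on $\C^N$ by $\varrho=1$ on the unit sphere and $\varrho(\zeta\cdot x)=|\zeta|\varrho(x)$. This is the radius function of a weighted Sasaki sphere. Thus $\log\varrho$ is psh, and strictly so transversally to the orbits.

\begin{prop}\label{prop:graph}
Let $p_0\in\cC'\setminus\{0\}$, and let $\mathcal N\subset\C^N$ be a linear complement of $T_{p_0}\cC'$. There are a neighborhood $O\subset\cC'$ of $p_0$, a tube $\hat O=\{p+\nu:p\in O,\ \nu\in\mathcal N,\ |\nu|<c\}$, and holomorphic maps
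\[
H_\rho:\{|\zeta|<c\}\times O\to\hat O,\qquad H_\rho(\zeta,p)-p\in\mathcal N,\qquad |H_\rho(\zeta,p)-p|\le o(1),
\]
with the following property. For $0<|\zeta|<c$, the map $\zeta^{-1}\cdot x_\rho$ sends the preimage of $\hat O$ in $U_\rho(1)$ biholomorphically onto the graph $H_\rho(\zeta,O)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:filt}\ref{F2} to $P_b(x_\rho)\in\mathcal O_{\lambda_b}$, with a basis of monomials and with $\lambda>\Lambda_0e_b'$. These monomials are bounded by $C\varrho^{e'_b}$. So is $r^\lambda$, by \eqref{eq:x} and $|x_\rho|\le C\varrho(x_\rho)$. Therefore
\begin{equation}\label{eq:thin}
|P_b(x_\rho)|\le o(1)\,\varrho(x_\rho)^{e_b'}\qquad\text{on }U_\rho(1).
\end{equation}
This inequality is invariant under $\C^*$. Choose a connected product neighborhood $\hat O$ whose closure meets $\cC'$ only in $\bar O$. By \eqref{eq:thin}, the image of $\zeta^{-1}\cdot x_\rho$ meets $\hat O$ only in $\{|\nu|\le o(1)\}$, uniformly in $\zeta$. Decrease $c$ so that $\zeta\cdot\hat O$ misses $x_\rho(\{1/2\le r\le1\})$ for $|\zeta|\le c$. Projection along $\mathcal N$ then gives a proper holomorphic map
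\[
\{(\zeta,q):0<|\zeta|<c,\ \zeta^{-1}\cdot x_\rho(q)\in\hat O\}\longrightarrow\{0<|\zeta|<c\}\times O
\]
between manifolds of dimension $n+1$. Its fibers are finite by \eqref{eq:r2}, so it is a branched covering.

For $|\zeta|=c/2$, the points $q$ lie in a fixed compact annulus by \eqref{eq:x}. There $x_\rho$ converges smoothly to the embedding $x$. Hence the covering has degree one and is a biholomorphism. Its inverse defines $H_\rho$ for $\zeta\ne0$. Being bounded, $H_\rho$ extends across $\zeta=0$.
\end{proof}

Finitely many tubes cover $\cC'\cap\{\varrho=1\}$. By \eqref{eq:thin}, $x_\rho$ therefore embeds $\{\varrho(x_\rho)<c\}$ as a closed submanifold of $\{0<\varrho<c\}$. Its closure is analytic, by the Remmert--Stein theorem. The normalization has a single point over $0$, because the link is connected. Thus \emph{$Y$ is a normal complex space}.

\begin{lemma}\label{lem:disc}
Let $D$ be a prime divisor over $o$ on a normal modification of $\cC$. Every point of $D$ outside a proper analytic subset has a coordinate polydisc $\mathbb D^n$, with $D=\{z_1=0\}$, for which the following holds. There are holomorphic maps $\gamma_\rho:\mathbb D^n\to Y_\rho$, with $\gamma_\rho^{-1}(y)=\{z_1=0\}$, which converge on $\{z_1\neq0\}$ to the projection $\gamma:\mathbb D^n\to\cC$.
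\end{lemma}

\begin{proof}
Write $\min_a\operatorname{ord}_D(x_a)/k_a=k/\ell$. The map
\[
p(\zeta,z')=\zeta^{-k}\cdot x(\gamma(\zeta^\ell,z'))
\]
is holomorphic. If the coordinates are centered outside a proper analytic subset of $D$, then $p_0=p(0,0)\neq0$. For $e^\ell=1$ we have $p(e\zeta,z')=e^{-k}\cdot p(\zeta,z')$, so $e^{-k}$ belongs to the finite stabilizer $\Gamma$ of $p_0$.

Choose $\mathcal N$ and $O$ in Proposition \ref{prop:graph} to be $\Gamma$-invariant. By uniqueness of the graph, $H_\rho(g^{-1}\zeta,g\cdot p)=g\cdot H_\rho(\zeta,p)$ for $g\in\Gamma$. Hence $\zeta^k\cdot H_\rho(\zeta^k,p(\zeta,z'))$ is invariant under $\zeta\mapsto e\zeta$. It is thus a holomorphic function of $(z_1,z')=(\zeta^\ell,z')$ on a small polydisc independent of $\rho$. Compose it with $x_\rho^{-1}$ and extend across $z_1=0$ by Riemann's theorem.
\end{proof}

\subsection{Convergence of the canonical models}

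\begin{prop}\label{prop:pluri}
For each $m\ge1$, the regular sections of $K^m$ at $y$ degenerate to the span of the regular homogeneous sections on $\cC$.
\end{prop}

\begin{proof}
If $s$ is regular, then $|s|^{2/m}$ is integrable. The mean value inequality gives $s=O(r^{-mn})$, which is \ref{D1}.

Let $s_i\to s$ be as in \ref{D2}, and apply Lemma \ref{lem:disc} to each exceptional divisor of an equivariant resolution $\widetilde\cC$. The forms $\gamma_{\rho_i}^*s_i$ are holomorphic on $\mathbb D^n$ and converge to $\gamma^*s$ on $\{z_1\ne0\}$. By the maximum principle, $\gamma^*s$ is holomorphic. So $s$ is regular, and so are its Fourier components.

For \ref{D3}, call a homogeneous form \emph{good} if it has regular approximants. We first prove a criterion.

\smallskip
\emph{Claim. Let $s_1,\dots,s_l$ be good sections of $K^k$ without common zero on $\cC\setminus\{o\}$. Let $\tau$ be a homogeneous section of $K^m$ such that, for some $\beta>0$,
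\begin{equation}\label{eq:int}
\int_{r<1}|\tau|^2\Bigl(\sum|s_j|^2\Bigr)^{-(m-1)/k}r^{-\beta}\omega_\cC^n<\infty .
\end{equation}
Then $\tau$ is good. For $m=1$ no $s_j$ are needed.}
\smallskip

Give $K^{m-1}$ on $U_\rho(R)$ the possibly singular metric $(\sum|s_{j,\rho}|^2)^{-(m-1)/k}e^{-r^\beta}$. Its curvature is at least $cr^{\beta-2}\omega_\rho$. The manifold $U_\rho(R)$ carries the complete K\"ahler metric
\[
\ddc\bigl(r^2-\log(R^2-r^2)-\log(C-\log|x_\rho|^2)\bigr),
\]
so the $L^2$ estimate for $(n,1)$-forms applies \cite{De}. Let $\tilde\tau$ be the projection of $\tau$ to the bundle $K^m$ of $Y_\rho$, cut off on $\{\eps<r<2\eps\}$. We solve $\db v=\db\tilde\tau$ with $\|v\|^2\le C\|r^{1-\beta/2}\db\tilde\tau\|^2$ in the weighted norm.

As $\rho\to0$, the upper limit of the right side is at most $C$ times the integral \eqref{eq:int} over $\{\eps<r<2\eps\}$. Letting $\eps\to0$ slowly, the sections $\tilde\tau-v$ converge to $\tau$. Since the $s_{j,\rho}$ are regular, the metric is locally bounded below on a resolution of $Y$. So $\tilde\tau-v$ is locally square integrable there, and hence regular. This proves the Claim.

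Now let $\tau$ be a regular homogeneous section of $K^m$. Include it in a finite family $\sigma$ of such sections with no common zero on $\cC\setminus\{o\}$. Choose $\widetilde\cC$ and an effective invariant divisor $G$ over $o$ with $-G$ so ample that each $pK_{\widetilde\cC}-G$, $0\le p<m$, is generated by a finite set $B_p$ of homogeneous sections. For $k=qm+p$, let $A_k$ be the set of products of $q$ elements of $\sigma$ with one element of $B_p$. In local frames on $\widetilde\cC$, if $s_G$ is an equation of $G$, then
\[
\sum_{s\in A_k}|s|^2\asymp|\sigma|^{2q}|s_G|^2 .
\]
Hence, for an element of $A_{k+1}$ and the family $A_k$, the integrand in \eqref{eq:int} is at most $Cr^{-\beta}\le C|x|^{-\beta/2}$ times a smooth volume form on $\widetilde\cC$. This is integrable for small $\beta$. Starting from $A_1$, the Claim shows by induction that all $A_k$ consist of good forms.

Finally apply the Claim to $\tau$ and $A_{qm}$. The density is at most $C|s_G|^{-2/q}|x|^{-\beta/2}$, which is integrable for large $q$ and small $\beta$.
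\end{proof}

Choose $m$ and a noncritical $\Lambda_1$ such that a homogeneous basis $\sigma=(\sigma_0,\dots,\sigma_k)$ of the regular sections of $K^m$ of degree less than $\Lambda_1$ generates $mK_E$ and gives a closed embedding $F=(x,[\sigma]):E\to\C^N\times\mathbb P^k$. Fix regular approximants $\sigma_\rho$. Lemmas \ref{lem:three} and \ref{lem:filt} give
\begin{equation}\label{eq:sigma}
cr^{\Lambda_1}\le|\sigma_\rho|\le Cr^{-mn-1}\qquad\text{on }U_\rho(1).
\end{equation}
Define
\[
\Omega_E=e^{|x|^2}|\sigma|^{2/m}\omega_\cC^n,\qquad\Omega_\rho=e^{|x_\rho|^2}|\sigma_\rho|^{2/m}\omega_\rho^n ,
\]
and let $\eta_E=\ddc\log\Omega_E$ and $\eta_\rho=\ddc\log\Omega_\rho$. Then $\eta_E$ is a K\"ahler form on $E$ and $\eta_\rho\ge0$. For each $\rho$, the ratio $\Omega_\rho/\Omega$ is bounded above near $y$.

\begin{prop}\label{prop:model}
If $E$ is smooth, then $M$ is smooth. Moreover, there are smooth embeddings $\Psi_\rho$ of an exhaustion of $E$ onto neighborhoods of $\pi^{-1}(y)$, converging to the identity on $\cC\setminus\{o\}$ in the chart of $Y_\rho$, such that $\Psi_\rho^*J\to J_E$ and $\Psi_\rho^*\Omega_\rho\to\Omega_E$ locally smoothly on $E$.
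\end{prop}

\begin{proof}
Let $Z_\rho$ be the closure of the image of $(x_\rho,[\sigma_\rho])$. Over any fixed ball in $\C^N$ it is an analytic set of pure dimension $n$. For large $q$, the variety $F(E)$ is cut out by polynomials $Q(x,\sigma)$ which are homogeneous of degree $q$ in $\sigma$. By Serre vanishing, the monomials of this type span the regular homogeneous sections of $K^{qm}$.

Apply Lemma \ref{lem:filt}\ref{F2} to $Q(x_\rho,\sigma_\rho)$, with a basis of monomials and $\lambda>q\Lambda_1$. By \eqref{eq:sigma},
\[
|Q(x_\rho,\sigma_\rho)|\le o(1)|\sigma_\rho|^q .
\]
So, over the ball, $Z_\rho$ lies in an $o(1)$-neighborhood of $F(E)$. In a holomorphic product chart around a point of $F(E)$, it is therefore a branched covering of $F(E)$. Every such chart meets $F(\cC\setminus\{o\})$, where the degree is one. Hence $Z_\rho$ is locally the graph of a holomorphic map which tends to zero. In particular $Z_\rho$ is a resolution of $(Y,y)$, and it converges smoothly to $F(E)$. Let $\Psi_\rho$ be the inverse of the nearest point projection.

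The forms $\sigma_\rho$ are holomorphic on $Z_\rho$. In the graph charts they converge to $\sigma$ outside an analytic subset, and hence everywhere. So $\Omega_\rho\to\Omega_E$ and $\eta_\rho\to\eta_E$ smoothly. Thus $K_{Z_\rho}$ is positive, and $Z_\rho$ is the canonical model.
\end{proof}

\section{Uniform estimates}\label{sec:est}

\subsection{The comparison principle}
Let $\omega(t)$ be a canonical flow and put $h=\log(\Omega/\omega_0^n)$. By \ref{D1} and \eqref{eq:sigma} at a fixed scale, $|h|\le C(1+|\log r|)$. We have $\omega(t)=\omega_0+t\eta+\ddc w$, and $u=w+th$ solves
\begin{equation}\label{eq:MA}
\dot u=\log\frac{\omega[u]^n}{\omega_0^n},\qquad\omega[u]:=\omega_0-t\Ric(\omega_0)+\ddc u,\qquad u(0)=0 .
\end{equation}
A function $v$ is a \emph{subsolution} if $\omega[v]>0$ and $\dot v\le\log(\omega[v]^n/\omega_0^n)$. It is a \emph{supersolution} if the reverse inequality holds wherever $\omega[v]>0$. Both are assumed continuous up to $t=0$ and smooth for $t>0$. We use the same words for the equivalent equation for $w$. The rescaled flow $\omega_\rho(t)=\rho^{-2}\omega(\rho^2t)$ on $Y_\rho$ has potential $u_\rho(t)=\rho^{-2}u(\rho^2t)$.

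The next two lemmas hold for any initial K\"ahler metric on $X$. The local part of the first also holds on $\cC$.

\begin{lemma}\label{lem:comp}
Let $v$ be a subsolution and $v'$ a supersolution on $\{0<r\le R\}\times[0,t_1]$, with $\sup_t(v-v')\le o(|\log r|)$ as $r\to0$. Then $v-v'$ is bounded by its supremum over $\{t=0\}\cup\{r=R\}$. If both are defined on $X\times[0,t_1]$, then it is bounded by its supremum over $\{t=0\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:x}, the function $v-v'+\eps\log|x_\rho|^2-\eps t$ tends to $-\infty$ at $y$. At an interior maximum we would have $\omega[v']\ge\omega[v]>0$ and $\dot v>\dot v'$, which is impossible. Letting $\eps\to0$ proves the first statement. In the global case, suppose that $\sup(v-v'-\eps t)$ exceeds its initial supremum. By the first statement it is then attained, which gives the same contradiction.
\end{proof}

\begin{lemma}\label{lem:conc}
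We have $\ddot u=\ddot w\le n/t$. Consequently, for $2t\le T$,
\[
\frac{u(2t)-u(t)}t-n\le\dot u(t)\le\frac{u(t)}t+n ,
\]
and the same holds for $w$.
\end{lemma}

\begin{proof}
We rescale time, as in \cite{GLZ}. Put $a_\pm=1\pm\eps$ and
\[
v(t)=\tfrac12\sum_\pm\bigl(u(a_\pm t)-nt\,a_\pm\log a_\pm\bigr).
\]
Then $\omega[v]$ is the convex combination of the forms $a_\pm^{-1}\omega(a_\pm t)$ with coefficients $a_\pm/2$. By concavity of $\log\det$, the function $v$ is a subsolution. Since $v-u$ is bounded, $v\le u$. Expanding to second order in $\eps$ gives $\ddot u\le n/t$. The other bounds follow by integration.
\end{proof}

\subsection{Estimates on the conical region}

\begin{prop}\label{prop:conical}
There is $\eps_0>0$ such that, on $\{t\le\eps_0r^2\}\subset X\times[0,T]$,
\begin{equation}\label{eq:conical}
r^j|\nabla^ju|+r^{j+2}|\nabla^j(g(t)-g_0)|\le C_jt\qquad\text{for all }j\ge0 .
\end{equation}
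Moreover,
\begin{equation}\label{eq:crude}
u_\rho\ge-Ct(1+|\log r|)\qquad\text{on }U_\rho(1)\times[0,\eps_0].
\end{equation}
\end{prop}

\begin{proof}
We work on $Y_\rho$, where $\{r\ge1/4\}$ has uniformly bounded geometry. Let $b=\log(|\sigma_\rho|^{2/m}|x_\rho|^{2A})$. For large $A$, \eqref{eq:x} and \eqref{eq:sigma} give $-C(1+|\log r|)\le b\le C$ on $U_\rho(1)$. Also $\ddc b\ge\Ric(\omega_\rho)$. Let $\chi$ be a cutoff supported in $\{r<1\}$ and equal to $1$ on $\{r\le1/2\}$. For small $t$, the function $v=t(\chi b-C)$ has $\omega[v]\ge\frac12\omega_\rho$ on all of $X$, so it is a subsolution if $C$ is large. Since $\sigma_\rho$ is regular, $v-u_\rho$ is bounded above. Thus $u_\rho\ge v$. This proves \eqref{eq:crude}, and it gives $u_\rho\ge-Ct$ on $\{r\ge1/4\}$.

The rest of the proof is local. Around any point of $\{r\ge1\}$, take a holomorphic chart $\{|z|\le1\}$ in which $\omega_\rho=\ddc p$ is uniformly equivalent to the Euclidean metric and $p$ has bounded derivatives. Let $\psi=-(n+1)\log(1-|z|^2)$, so that $(\ddc\psi)^n=ce^\psi dV$. For small $t$ and $\eps$, the function $(t+\eps)\psi+Ct$ is a supersolution which is infinite on the boundary. Hence $|u_\rho|\le Ct$ on $\{|z|\le1/2\}$.

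Given $\eps>0$, the functions $\pm\eps(t+c|z|^2)$ are super- and subsolutions for $t\le c'\eps$, and they bound $u_\rho$ on $|z|=1/2$ for these times. So $|u_\rho|\le\eps t$ at the center. The center being arbitrary, $u_\rho/t\to0$ uniformly as $t\to0$.

Now $\varphi=p+u_\rho+t\log\det p_{i\bar j}$ solves $\dot\varphi=\log\det\varphi_{i\bar j}$. On a ball of radius $\sqrt t$ and the time interval $(0,t]$, it differs by $o(t)$ from a solution which is quadratic in $z$ and linear in time. By Theorem \ref{thm:savin}, $D^2u_\rho\to0$ uniformly as $t\to0$. The spatial difference quotients of $u_\rho$ therefore solve linear parabolic equations with coefficients close to $p^{i\bar j}$, bounded right side and zero initial data. The $L^p$ and Schauder estimates up to $t=0$ bound all derivatives of $u_\rho$ for $t\le\eps_0$. Since $u_\rho(0)=0$, scaling back gives \eqref{eq:conical}.
\end{proof}

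\subsection{Estimates on the expander region}
The $C^2$-estimate below adapts the argument of Bedford and Taylor \cite{BT}, with the vector fields of Lemma \ref{lem:dbar} in place of the automorphisms of the ball.

\begin{prop}\label{prop:interior}
On each compact subset of $(\cC\setminus\{o\})\times[0,\infty)$, the metrics $\omega_\rho(t)$ are uniformly equivalent to $\omega_\rho$, and all derivatives of $u_\rho$ are uniformly bounded.
\end{prop}

\begin{proof}
Fix $t_1$, and $R$ with $4t_1\le\eps_0R^2$. Take finitely many homogeneous vector fields of degree greater than $\lambda_0$ which span the tangent bundle of $\cC\setminus\{o\}$. Let $Z$ be the real or imaginary part of one of their approximants, with flow $\Phi_\vartheta$. Then $r^j|\nabla^jZ|\le Cr^2$ on $U_\rho(2R)$. So, on $\{0<r\le R\}$ and for small $\vartheta$,
\begin{equation}\label{eq:avg}
\tfrac12\sum_\pm\Phi_{\pm\vartheta}^*\omega_\rho\le\omega_\rho+C\vartheta^2\ddc r^2 .
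\end{equation}
Define
\[
v=\tfrac12\sum_\pm\Bigl(u_\rho\circ\Phi_{\pm\vartheta}+t\log\frac{\Phi_{\pm\vartheta}^*\omega_\rho^n}{\omega_\rho^n}\Bigr)+C\vartheta^2r^2 .
\]
By \eqref{eq:avg}, $\omega[v]\ge\frac12\sum_\pm\Phi_{\pm\vartheta}^*\omega_\rho(t)$. So $v$ is a subsolution, by concavity of $\log\det$. The maps $\Phi_\vartheta$ lift to $M$, so $\log(\Phi_\vartheta^*\Omega/\Omega)$ is bounded. By \eqref{eq:w}, $v-u_\rho$ is then bounded. On $\{t=0\}\cup\{r=R\}$ it is at most $C\vartheta^2$, by \eqref{eq:conical}. Lemma \ref{lem:comp} gives $Z(Zu_\rho)\le C$. Adding the bounds for the real and imaginary parts, we get $\omega_\rho(t)\le C\omega_\rho$ on compact annuli, for $t\le t_1$.

On such annuli $u_\rho\le C$ and $|\Delta_{\omega_\rho}u_\rho|\le C$, while $u_\rho$ is bounded on $\{r=R\}$. By the Harnack inequality $u_\rho$ is bounded. Lemma \ref{lem:conc} then bounds $\dot u_\rho$ for $0<t_0\le t\le t_1/2$, so the metrics are uniformly equivalent there. Higher derivatives are bounded by \cite{SW}. Small times are covered by \eqref{eq:conical}.
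\end{proof}

When $M$ is smooth we can also estimate across the exceptional set.

\begin{lemma}\label{lem:schwarz}
Suppose that $M$ is smooth and that the flow is smooth on $M$ for $t>0$. On $\{r\le R\}\times[t_0,t_1]$, with $t_0>0$, suppose that $\eta$ is K\"ahler and $|\Rm(\eta)|+|w|+|\dot w|\le A$. Suppose also that $\tr_{\omega(t)}\eta\le A$ on $\{r=R\}$. Then $C^{-1}\eta\le\omega(t)\le C\eta$ for $t\ge2t_0$, where $C=C(n,A,t_0,t_1)$.
\end{lemma}

\begin{proof}
The parabolic Schwarz lemma gives $(\partial_t-\Delta)\log\tr_\omega\eta\le C\tr_\omega\eta$. On $X$ we have $(\partial_t-\Delta)w\ge t_0\tr_\omega\eta-A-n$. For large $B$, consider
\[
(t-t_0)\log\tr_\omega\eta-Bw+\eps\log|x_\rho|^2 .
\]
It attains its maximum at a point of $X$. If the maximum is interior, then $\tr_\omega\eta\le C$ there. Letting $\eps\to0$ gives the lower bound on $\omega(t)$. The upper bound follows from the bound on $\dot w$, together with a bound on $\Omega/\eta^n$, which we include in $A$.
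\end{proof}

\section{The flow out of the singularities: Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Construction of the flow}\label{sub:exist}
Uniqueness of the canonical flow follows from Lemma \ref{lem:comp}. For existence we cannot apply Theorem \ref{thm:BG} directly, so we first move the initial class slightly.

Let $\widetilde M$ be a resolution of $Y$ which is an isomorphism over $X$. Near the fiber over $y$, the function $r^2$ is continuous and psh. By \eqref{eq:r2} and the Skoda--El Mir theorem, $\omega_0$ and $\ddc r^2-\omega_0$ extend by zero to closed positive currents, whose sum is $\ddc r^2$. Their local potentials are upper semicontinuous with continuous sum. Hence
\begin{equation}\label{eq:cont}
\omega_0\text{ and }\ddc r^2-\omega_0\text{ have continuous local potentials on }\widetilde M .
\end{equation}
In particular $[\omega_0]$ has degree zero on every curve over $y$.

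Take $\widetilde M$ to be obtained from $M$ by blow-ups. For $0<t\le T_0$, with $T_0$ small, $\omega_0+t\eta$ dominates a Hermitian form on $M$. By \eqref{eq:cont} and Richberg's theorem, $\widetilde M$ is therefore K\"ahler. A $(1,1)$-class on $\widetilde M$ which vanishes on the contracted curves is pulled back from $M$, because $M$ has rational singularities \cite[Lemma 3.3]{HP}. So $\omega_0=\theta+\ddc\varphi_0$, where $\theta$ is smooth with local potentials on $M$ and $\varphi_0$ is continuous. By Richberg's theorem again, $[\theta+t\eta]$ is a K\"ahler class for $0<t\le T_0$.

For small $s>0$, Theorem \ref{thm:BG} now gives a bounded solution on $X\times[0,T_0/2]$ of
\[
\dot w^s=\log\frac{(\omega_0+(s+t)\eta+\ddc w^s)^n}{\Omega},\qquad w^s(0)=0 .
\]
It also gives a bounded $\psi$, smooth on $X$, with $(\omega_0+T_0\eta+\ddc\psi)^n=c\,\Omega$. The functions
\[
\frac{s+t}{T_0}\psi+nt\log t-C(1+t)\qquad\text{and}\qquad C(1+t)-\varphi_0
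\]
are a subsolution and a supersolution. So $|w^s|\le C$, uniformly in $s$.

The function $w^s$ defines a flow starting from the metric $\omega_0+s\eta\ge\frac12\omega_0$, and these metrics converge to $\omega_0$ smoothly on $X$. At each \emph{fixed} scale $\rho$, the proofs of Propositions \ref{prop:conical} and \ref{prop:interior} apply to these flows, with two changes. In the first, add $t\log(\omega_0^n/(\omega_0+s\eta)^n)$ to the global subsolution. In the second, add
\[
\frac s{2\rho^2}\sum_\pm\log\frac{\Phi_{\pm\vartheta}^*\Omega}\Omega
\]
to $C\vartheta^2r^2$. This term accounts for $s\eta$ in \eqref{eq:avg}, and it is $O(\vartheta^2)$ because $\Phi_\vartheta$ lifts to a holomorphic flow on $M$.

Hence, for some $T>0$ independent of $s$, the flows satisfy uniform estimates of all orders on compact subsets of $X\times[0,T]$. A limit as $s\to0$ is a canonical flow. If $M$ is smooth, Lemmas \ref{lem:conc} and \ref{lem:schwarz} apply to $w^s$ as well. The limit is then a smooth K\"ahler--Ricci flow on $M\times(0,T]$, in the classes $[\omega_0]-tc_1(M)$.

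\subsection{Tangent flow at singular points}\label{sub:tangent}
By Proposition \ref{prop:interior}, every sequence $\rho\to0$ has a subsequence along which $u_\rho$ converges to a solution $u_\infty$ of \eqref{eq:MA} on $(\cC\setminus\{o\})\times[0,\infty)$. Put
\[
w_\rho=u_\rho-t\log\frac{\Omega_\rho}{\omega_\rho^n},\qquad w_\infty=u_\infty-t\log\frac{\Omega_E}{\omega_\cC^n}.
\]

\begin{prop}\label{prop:growth}
For every $t_1$, we have $\sup_{t\le t_1}|u_\infty|\to0$ as $r\to\infty$, and $\sup_{t\le t_1}|w_\infty|=o(|\log r|)$ as $r\to0$.
\end{prop}

\begin{proof}
By \eqref{eq:conical}, $|\dot u_\infty|\le Ct/r^2$ for $t\le\eps_0r^2$. This gives the first statement.

\emph{Upper bound.} Apply Lemma \ref{lem:disc} to a divisor of $E$ over $o$. By \eqref{eq:r2}, the function
\begin{equation}\label{eq:psi}
(u_\rho(t)+r^2)\circ\gamma_\rho+t\log\frac{\gamma_\rho^*\omega_\rho^n}{dV}
\end{equation}
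is psh on $\{z_1\neq0\}$. It is locally bounded above near $\{z_1=0\}$, by \eqref{eq:w} and because regular forms pull back to holomorphic forms. So it extends as a psh function. The maximum principle in $z_1$ and Proposition \ref{prop:interior} bound it above on a smaller polydisc, uniformly in $\rho$ and $t\le t_1$.

In the limit, the $t_1\eta_E$-psh functions $w_\infty(t)+r^2$ are uniformly bounded above near every point of $E$ outside an analytic set of codimension two. Since $E$ is normal, their regularized supremum extends across that set. Hence $w_\infty\le C$ on $\{r\le1\}\times[0,t_1]$.

\emph{Uniform charts.} Given $p_0\in\cC'\cap\{\varrho=1\}$, choose a coordinate with $x_a(p_0)\neq0$. Apply Proposition \ref{prop:graph} with $\mathcal N\subset\{x_a=0\}$, and let $\Sigma=O\cap\{x_a=x_a(p_0)\}$. Define
\[
\kappa_\rho(\zeta,p)=x_\rho^{-1}(\zeta\cdot H_\rho(\zeta,p)),\qquad z=(\zeta,p)\in\{|\zeta|<c\}\times\Sigma .
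\]
The hyperplane $\{x_a=x_a(p_0)\}$ is transverse to the orbits. By \eqref{eq:thin}, finitely many of these maps, restricted to fixed compact subsets of their domains, therefore cover $\{\varrho(x_\rho)<c'\}$ for some $c'>0$. The bound on \eqref{eq:psi} holds equally for $\kappa_\rho$. With $\dot u_\rho\le u_\rho/t+n$, it gives
\begin{equation}\label{eq:vol}
\kappa_\rho^*\omega_\rho(t)^n\le C\,dV\qquad\text{for }0<t_0\le t\le t_1 .
\end{equation}
Let $P=\log\varrho^2+\varrho^2$. Then $P\circ x_\rho\circ\kappa_\rho-\log|\zeta|^2$ converges smoothly to $\log\varrho(p)^2+|\zeta|^2\varrho(p)^2$, which is strictly psh for small $\zeta$. After decreasing $c$ and $c'$, we have $\ddc(P\circ x_\rho\circ\kappa_\rho)\ge c_1\ddc|z|^2$ on $\{\zeta\neq0\}$.

\emph{Lower bound.} We follow B\l ocki's use of the Alexandrov estimate \cite{Bl}. Fix $t\in[t_0,t_1]$ and $\eps>0$, and let $W=w_\rho(t)-\eps P\circ x_\rho$. For each $\rho$ the function $w_\rho$ is bounded below, so $W\to+\infty$ at $y$. Thus $W$ attains its minimum on $\{0<r\le1\}$. If this happens where $\varrho(x_\rho)\ge c'$, the minimum is at least $-C$. Otherwise it happens at a point $\kappa_\rho(z_0)$, where the chart contains a ball $B(z_0,d)$ of fixed radius.

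Put $G=W\circ\kappa_\rho+c_1\eps|z-z_0|^2$. Since $\ddc w_\rho\le\omega_\rho(t)$, we have $\ddc G\le\kappa_\rho^*\omega_\rho(t)$. For each real linear function $l$ of norm less than $c_1\eps d$, the function $G-l$ attains its minimum over the ball at an interior point with $\zeta\ne0$. At these points $W\circ\kappa_\rho\le\min W+C\eps$ and $D^2G\ge0$. Hence, by \eqref{eq:vol},
\[
\det D^2G\le C(\det G_{i\bar j})^2\le C
\]
there. By the area formula for $DG$, these points form a set of measure at least $c_\eps$. One of them therefore has $|\zeta|\ge c_\eps'$, and there $W\circ\kappa_\rho\ge-C_\eps$ by Proposition \ref{prop:interior}. Thus $\min W\ge-C_\eps$.

In the limit, $w_\infty\ge-C\eps|\log r|-C(\eps,t_0,t_1)$ for $t\in[t_0,t_1]$. For $t\le t_0\le\eps_0$, \eqref{eq:crude} gives $w_\infty\ge-Ct_0(1+|\log r|)$. Since $\eps$ and $t_0$ are arbitrary, the proposition follows.
\end{proof}

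By Lemma \ref{lem:comp}, at most one solution of \eqref{eq:MA} on the cone has the two properties in Proposition \ref{prop:growth}. So $u_\rho\to u_\infty$ without passing to subsequences, and $u_\infty$ depends only on $\cC$.

These properties are preserved by the Reeb flow and by parabolic dilations, since both lift to $E$. Hence $u_\infty$ is $\xi$-invariant and
\begin{equation}\label{eq:ss}
\tfrac12r\partial_ru_\infty+t\dot u_\infty=u_\infty .
\end{equation}
Thus $\omega_E(t):=\omega[u_\infty]$ is self-similar. At $t=1$ put $f=\frac12r^2+\frac12r\partial_ru_\infty+n$. Let $\Theta$ be a local holomorphic volume form invariant under $r\partial_r$ and $\xi$. Then
\begin{equation}\label{eq:phi}
\varphi=\tfrac12r^2+u_\infty(1)+\log(\omega_\cC^n/|\Theta|^2)
\end{equation}
is a $\xi$-invariant potential of $\omega_E=\omega_E(1)$, and $f=\frac12r\partial_r\varphi$. So $\nabla f=r\partial_r$. By \eqref{eq:ss} we also have $f=\frac12r^2+u_\infty-\dot u_\infty+n$. Applying $\ddc$ and $\frac12r\partial_r$ to this identity gives
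\begin{equation}\label{eq:sol}
\omega_E+\Ric(\omega_E)=\ddc f,\qquad\Delta f+|\partial f|^2=f .
\end{equation}

It remains to bound the potentials. The construction in \cite[Section 5.5]{CHL}, which works for any K\"ahler cone, gives a compact space as in Definition \ref{def:space} which is holomorphically isometric to $\cC$ near its singular point. Compare its canonical flow with $u_\infty$ near the vertex, using Lemma \ref{lem:comp}. This shows that $w_\infty$ is bounded there for small $t$, and hence for all $t$ by self-similarity. Since $\omega_E(t)=t\eta_E+\ddc(w_\infty+r^2/2)$, this proves \ref{A2}.

\subsection{Convergence to the initial data}
Fix a large $A$ and let $D_t=\{0<r\le A\sqrt t\}\subset X$. Taking $\rho=\sqrt t$ in \eqref{eq:vol} and Proposition \ref{prop:interior}, we get
\begin{equation}\label{eq:small}
\Vol_{g(t)}(D_t)\le C_At^n .
\end{equation}
On $\partial D_t\times[0,t]$ we have $w\le C_At|\log t|$, by \eqref{eq:conical} and the bound on $h$. By \eqref{eq:r2} and $\eta^n\le C\Omega$, the function $Ct-r^2$ is a supersolution for $w$. So $w(t)\le C_At|\log t|$ on $D_t$, and Lemma \ref{lem:conc} gives $\omega(t)^n\le t^{-C_A}\Omega$ there for small $t$. Outside $D_t$ we have $\omega(t)^n\le C\omega_0^n\le Cr^{-C}\Omega$.

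Together with \eqref{eq:small}, these bounds show that $\int_X(\omega(t)^n/\Omega)^\eps\,\omega(t)^n$ is uniformly bounded for some $\eps>0$. So the densities of $\omega(t)^n$ on $\widetilde M$ are bounded in $L^{1+\eps}$. The total volumes are bounded below, and Theorem \ref{thm:NV} applies. By \eqref{eq:small}, every point of $D_t$ is within distance $C_At^{n/q}$ of $\partial D_t$. Hence $\operatorname{diam}_{g(t)}D_t\to0$.

Outside $D_t$ we have $|g(t)-g_0|\le CA^{-2}$. Up to errors which vanish with $t$, both spaces are therefore obtained from $(1+CA^{-2})$-bi-Lipschitz metrics on $X\setminus D_t$ by collapsing the boundary to a point. Letting $t\to0$ and then $A\to\infty$ proves \ref{A1}.

\subsection{Curvature control}
Suppose that $E$ is smooth. By Proposition \ref{prop:model} and Subsection \ref{sub:exist}, $M$ is smooth and the flow is smooth on $M$ for $t>0$.

Fix $t_1$ and a large $R$. On $\{r\le R\}$, the forms $\eta_\rho$ and $\Omega_\rho$ converge smoothly to $\eta_E$ and $\Omega_E$. So $nt\log t-Ct$ and $Ct+R^2-r^2$ are a subsolution and a supersolution for $w_\rho$, with $C$ independent of $\rho$. By \eqref{eq:conical} they bound $w_\rho$ on the parabolic boundary. Thus $|w_\rho|\le C$. Lemmas \ref{lem:conc} and \ref{lem:schwarz} and \cite{SW} now bound $\Psi_\rho^*\omega_\rho(t)$, its inverse and its derivatives on compact subsets of $E\times(0,\infty)$. Every limit equals $\omega_E(t)$ on $\cC\setminus\{o\}$. So $\omega_E(t)$ is smooth on $E$, and the convergence holds on all of $E$.

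Taking $\rho=\sqrt t$ gives $|\Rm(g(t))|\le C/t$ on $\{r\le R\sqrt t\}$. Elsewhere this bound follows from \eqref{eq:conical}.

Finally, the flow of Theorem \ref{thm:CDS} has scalar curvature $O(1/t)$. The logarithm of its volume form relative to $\Omega_E$ is thus $O(1+|\log t|)$ on compact sets, so its potential $w$ is locally bounded on $E$. Its potential $u$ decays at infinity. By the uniqueness in Subsection \ref{sub:tangent}, this flow is $\omega_E(t)$. This proves \ref{A3}.

\subsection{Uniqueness}
Let $(M',\omega'(t))$ be as in \ref{A4}. We show that its initial current has no Lelong numbers; compare \cite{GZ,DL}. Fix a smooth volume form $\Omega'$ on $M'$, let $\eta'=\ddc\log\Omega'$, and put
\[
\varphi_t=-\int_t^{T'}\log\frac{\omega'(s)^n}{\Omega'}\,ds,\qquad\text{so that}\qquad\omega'(t)=\omega'(T')-(T'-t)\eta'+\ddc\varphi_t .
\]
The scalar curvature of a compact flow is at least $-n/t$. Hence $\varphi_t-nt\log t+Ct$ is nondecreasing in $t$, and $\varphi_t$ converges as $t\to0$ to a quasi-psh function $\varphi_0$. By Jensen's inequality,
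\[
\int_{M'}e^{(\varphi_t-\varphi_0)/t}\,\Omega'\le\frac1t\int_0^t\int_{M'}\omega'(s)^n\,ds<\infty .
\]
So $e^{-\varphi_0/t}$ is integrable for every $t$, and the Lelong numbers of $\varphi_0$ vanish. The initial current therefore puts no mass on $M'\setminus X$, and it is the extension of $\omega_0$ by zero. By \eqref{eq:cont}, $\varphi_0$ is continuous. Thus $w'=\varphi_t-\varphi_0$ is bounded.

Near the exceptional set, \eqref{eq:r2} gives $t\eta'+\ddc(w'+r^2)\ge\omega'(t)$. By Richberg's theorem, $K_{M'}$ is positive there. So $M'$ is the canonical model and $\omega'(t)$ is a canonical flow. This proves \ref{A4}.

\subsection{Necessity of a smooth canonical model}
Suppose that a flow as in \ref{A4} satisfies $|\Rm|\le C/t$. By \ref{A4} it is the canonical flow. Base $(M,\omega_\rho(1))$ at a point of $\{r=1\}$. By \ref{A2} and Hamilton's compactness theorem, a subsequence converges to a complete K\"ahler manifold $\hat E$ of bounded curvature, which contains $(\cC\setminus\{o\},\omega_E)$ as an open set.

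By \eqref{eq:conical}, the maps $x_\rho$ are uniformly bounded on balls of fixed radius. They subconverge to a holomorphic extension $\hat x:\hat E\to\cC'$ of $x$. By \eqref{eq:x}, the complement of $\cC\setminus\{o\}$ in $\hat E$ is the analytic set $\hat x^{-1}(0)$. We must show that it is compact.

The function $f$ increases along rays, so it is bounded above on $\{r\le1\}$. Let $d_j$ be the degree of $\sigma_j$. Since $|\sigma_j|^{2/m}$ is integrable near $o$, the number $c_0=\min_j(n+d_j/m)$ is positive. Along a ray, the function \eqref{eq:phi} is convex in $\log r$, with derivative $2f$. It is at most $2c_0\log r+C$ for $r\le1$, because $w_\infty$ is bounded above. Hence $f\ge c_0$.

Being bounded near $\hat x^{-1}(0)$, the function $f$ extends smoothly to $\hat E$ by the first equation in \eqref{eq:sol}. The second gives $\Delta e^f\ge c_0$. Suppose that $\hat E\setminus\{r>1\}$ is noncompact. Its boundary is compact, so it contains balls $B(p,L)$ with $L$ arbitrarily large. Let $A$ exceed the supremum of $e^f$ on this set. Then $e^f-AL^{-2}d(p,\cdot)^2$ has an interior maximum in $B(p,L)$. Laplacian comparison gives $c_0\le CA/L$, which is false for large $L$.

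So $\hat x$ is proper, and it lifts to a resolution $\hat E\to\cC$. By \eqref{eq:sol}, $\ddc\log(e^f\omega_E^n)=\omega_E>0$. Hence $K_{\hat E}$ is positive and $\hat E=E$. This proves \ref{A5} and completes the proof of Theorem \ref{main}. \qed

\subsection{Examples}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose affine coordinates centered at a singular point, in which the Fubini--Study metric is Euclidean up to $O(|z|^2)$. Write $Y=\{f_d+f_{d+1}+\dots=0\}$. The rescalings $\{f_d+\rho f_{d+1}+\dots=0\}$ converge smoothly away from $0$ to $\cC=\{f_d=0\}$, which is a K\"ahler cone for the Euclidean metric. Normal projection gives the diffeomorphism required in Definition \ref{def:space}.

Blowing up the point resolves both $Y$ and $\cC$, with discrepancy $n-d$. If $d\ge n+1$, these blow-ups are the canonical models, and \ref{A3} applies. If $d\le n$, the singularity is canonical. Then $M$ is singular, and by \ref{A4} there is no smooth flow.
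\end{proof}

\begin{remark}
Suppose that $d\ge3$ and that $f_{d+1}$ is not in the Jacobian ideal of $f_d$, as for $x^4+y^4+z^4+x^2y^2z$. Then the germ is not biholomorphic to any K\"ahler cone. Otherwise it would be quasi-homogeneous, and its equation would satisfy $f=Zf$ for a holomorphic vector field $Z$. The terms of degree $d-1$ and $d$ force $Z$ to be $1/d$ times the Euler field, up to quadratic terms. The terms of degree $d+1$ then put $f_{d+1}$ in the Jacobian ideal of $f_d$.
\end{remark}

\begin{thebibliography}{CHL26b}
\bibitem[BT76]{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).
\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[B\l o05]{Bl} Z. B\l ocki, \emph{On uniform estimate in Calabi--Yau theorem}, Sci. China Ser. A 48 (2005).
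\bibitem[BG13]{BG} S. Boucksom and V. Guedj, \emph{Regularizing properties of the K\"ahler--Ricci flow}, in Lecture Notes in Math. 2086, Springer, 2013.
\bibitem[CHL26a]{CHL} L. Chen, M. Hallgren and L. Lavoyer, \emph{Expanding soliton models for K\"ahler--Ricci flow near conical singularities}, arXiv:2604.04223.
\bibitem[CHL26b]{CHL2} L. Chen, M. Hallgren and L. Lavoyer, \emph{K\"ahler--Ricci tangent flows in the analytic minimal model program}, arXiv:2608.19152.
\bibitem[CD20]{CD} R. Conlon and A. Deruelle, \emph{Expanding K\"ahler--Ricci solitons coming out of K\"ahler cones}, J. Differential Geom. 115 (2020).
\bibitem[CDS24]{CDS} R. Conlon, A. Deruelle and S. Sun, \emph{Classification results for expanding and shrinking gradient K\"ahler--Ricci solitons}, Geom. Topol. 28 (2024).
\bibitem[Dem82]{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982).
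\bibitem[DL17]{DL} E. Di Nezza and C. H. Lu, \emph{Uniqueness and short time regularity of the weak K\"ahler--Ricci flow}, Adv. Math. 305 (2017).
\bibitem[DS17]{DS} S. Donaldson and S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017).
\bibitem[EGZ09]{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem[GS18]{GS} P. Gianniotis and F. Schulze, \emph{Ricci flow from spaces with isolated conical singularities}, Geom. Topol. 22 (2018).
\bibitem[GLZ20]{GLZ} V. Guedj, C. H. Lu and A. Zeriahi, \emph{Pluripotential K\"ahler--Ricci flows}, Geom. Topol. 24 (2020).
\bibitem[GZ17]{GZ} V. Guedj and A. Zeriahi, \emph{Regularizing properties of the twisted K\"ahler--Ricci flow}, J. Reine Angew. Math. 729 (2017).
\bibitem[GPSS24]{GPSS} B. Guo, D. H. Phong, J. Song and J. Sturm, \emph{Diameter estimates in K\"ahler geometry}, Comm. Pure Appl. Math. 77 (2024).
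\bibitem[HP16]{HP} A. H\"oring and T. Peternell, \emph{Minimal models for K\"ahler threefolds}, Invent. Math. 203 (2016).
\bibitem[Kaw99]{Ka} Y. Kawamata, \emph{On the extension problem of pluricanonical forms}, Contemp. Math. 241 (1999).
\bibitem[NV24]{NV} D.-B. Nguyen and D.-V. Vu, \emph{Uniform diameter estimates for K\"ahler metrics in big cohomology classes}, arXiv:2410.18532.
\bibitem[P\u au07]{Pa} M. P\u aun, \emph{Siu's invariance of plurigenera: a one-tower proof}, J. Differential Geom. 76 (2007).
\bibitem[P\u au08]{Pa2} M. P\u aun, \emph{Regularity properties of the degenerate Monge--Amp\`ere equations on compact K\"ahler manifolds}, Chin. Ann. Math. Ser. B 29 (2008).
\bibitem[Sav07]{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).
\bibitem[SW12]{SW} M. Sherman and B. Weinkove, \emph{Interior derivative estimates for the K\"ahler--Ricci flow}, Pacific J. Math. 257 (2012).
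\bibitem[Siu98]{Siu} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. 134 (1998).
\bibitem[ST17]{ST} J. Song and G. Tian, \emph{The K\"ahler--Ricci flow through singularities}, Invent. Math. 207 (2017).
\bibitem[vC11]{vC} C. van Coevering, \emph{Examples of asymptotically conical Ricci-flat K\"ahler manifolds}, Math. Z. 267 (2011).
\bibitem[Wan13]{Wa} Y. Wang, \emph{Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013).
\end{thebibliography}
\end{document}
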